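\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\oX}{\overline{X}}
\newcommand{\sha}{\mathbin{\sqcup\mkern-3mu\sqcup}}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title[Finite periods of hyperbolic curves]{Finite periods of every affine
hyperbolic curve span spaces of exponential dimension}
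\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Finite multiple zeta values are coefficients modulo $p$ of iterated integrals
on $\bP^1\setminus\{0,1,\infty\}$. We consider the same coefficients on an
arbitrary affine hyperbolic curve over a number field. We prove that those of
length at most $k$ span a space of dimension $\gg k^{-2/3}M^{k/3}$, where $M$
is the first Betti number of the curve. The bound remains true on every set of
primes of positive upper density.
\end{abstract}
\maketitle

\section{Introduction}

Kaneko and Zagier \cite{KZ} attach to an index $(k_1,\ldots,k_r)$ the finite
multiple zeta value
$$
\zeta^\cA(k_1,\ldots,k_r)=
\Bigl(\sum_{0<m_1<\cdots<m_r<p}\frac{1}{m_1^{k_1}\cdots m_r^{k_r}}
\bmod p\Bigr)_p
\in\cA=\prod_p\F_p\Big/\bigoplus_p\F_p .
$$
They conjecture that these elements generate an algebra isomorphic to that of
the real multiple zeta values modulo $\zeta(2)$. Yasuda \cite{Y} showed that
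their real counterparts span all multiple zeta values, with the purpose of
obtaining information on the algebra generated by the $\zeta^\cA$. This has led
to an upper bound. If $Z_{\cA,k}$ is the span of the values of weight $k$, then
\begin{equation}\label{eq:upper}
\dim_\Q Z_{\cA,k}\le d_{k-3}\quad(k\ge3),\qquad
\sum_{k\ge0}d_kT^k=\frac1{1-T^2-T^3};
\end{equation}
see \cite{AHY}, \cite{J}, \cite[Theorem 8.11]{R}, and \cite[Theorem A]{S} for a
proof without motives. Equality is expected. The number $d_k$ grows like
$\psi^k$, where $\psi=1.3247\ldots$ is the real root of $\psi^3=\psi+1$.

The first unconditional results in the opposite direction are very recent.
Matsusaka \cite{M} proved that $(B_{p-3})_p$ and $(B_{p-5})_p$ are not both zero
in $\cA$. Bachmann \cite{B} proved that $(B_{p-3})_p$ and the Fermat quotient of
$2$ are non-zero.

Finite multiple zeta values are one instance of a construction that makes sense
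on any curve: expand an iterated integral at a point, and reduce the coefficient
of degree $p-1$ modulo $p$. We call the resulting elements \emph{finite periods}
(\S\ref{sec:fp}). In genus zero they are the finite polylogarithms of
Kontsevich and Elbaz-Vincent--Gangl \cite{EG} and their multiple versions
\cite{SS}. For a general theory of periods with values in $\cA$, see Rosen
\cite{R}.

This article gives a lower bound for all affine hyperbolic curves, of any genus
and over any number field. Theorem \ref{thm:main} says that if the curve has
first Betti number $M$, then the finite periods of length at most $k$ span a
space of dimension
$$
\gg k^{-2/3}M^{k/3}.
$$
There are $O(M^k)$ such periods. The rate $M^{1/3}$ depends only on the topology
of the curve: its field of definition and its height affect only the implied
constant. For finite multiple zeta values the bound exceeds $d_k^{\,0.82}$. For
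every curve over $\Q$ with $M\ge3$, it implies that the finite periods cannot
all be expressed by finite multiple zeta values of the same or smaller weight.

The proof is by a determinant. We pair two families of iterated integrals by
multiplying them and taking the class of the product in de Rham cohomology.
If the finite periods span a space of small dimension $d$, this pairing is
described by $d$ integer matrices. Modulo $p$, a linear combination of them has
rank at most $p$, since a coefficient of degree $p-1$ depends only on power
series modulo $t^p$. A non-zero minor is therefore divisible by too many primes.
The main point is to show that the matrices have large rank in characteristic
zero, whatever the hypothetical relations among the periods may be. This is
Proposition \ref{prop:key}.

The use of low rank modulo many primes is due to Matsusaka \cite{M}, and appears
in a simple form in \cite{B}. For real numbers, related determinants occur in
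Fauzan's work on $\zeta(5)$ (see \cite{FLSZ}), and a lower bound of power type
for the span of the odd zeta values was obtained by Fischler \cite{F}. Our proof
of Proposition \ref{prop:key} is modelled on Shidlovskii's lemma
\cite[Chapter 3]{Sh}. The control of denominators by polar parts in
Lemma \ref{lem:height} follows an idea familiar from Kedlaya's algorithm
\cite{Ke}.

The result falls short of the conjectures of Kaneko and Zagier. We do not reach
the expected growth rate $\psi$, and we do not prove that any individual value
is non-zero or transcendental.

\section{Notation}

\subsection{Notation for curves}
Let $K$ be a number field and let $\oX$ be a smooth, projective, geometrically
connected curve of genus $g$ over $K$, with function field $F$. Let $D\ne0$ be a
reduced effective divisor and put $X=\oX\setminus D$. We fix a point $b\in X(K)$
and a local parameter $t\in F$ at $b$.

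We write $\cO$ and $\Omega$ for the regular functions and the regular $1$-forms
on $X$, and $\fm\subset\cO$ for the ideal of $b$. The subspaces $\cO_n$ and
$\Omega_n$ consist of the elements with poles of order at most $n$ at each point
of $D$. Put
$$
m=\dim_K\Omega/d\cO=2g-1+\deg D,
$$
and choose $\omega_1,\ldots,\omega_m\in\Omega$ representing a basis of
$\Omega/d\cO$.

We treat two cases together.
\begin{itemize}
\item In the \emph{ordinary case} we put $Y=X$ and $M=m$. The letters are
$1,\ldots,m$.
\item In the \emph{tangential case} we put $Y=X\setminus\{b\}$ and $M=m+1$. The
letters are $0,1,\ldots,m$, and we choose a regular form $\omega_0$ on $Y$ with a
simple pole at $b$.
\end{itemize}
In both cases $M$ is the number of letters and the first Betti number of $Y$, and
the $\omega_i$ are linearly independent modulo $dF$. We always assume that $Y$ is
hyperbolic, that is, $M\ge2$. Tensor products and duals are taken over $K$.

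\subsection{Words and iterated integrals}
A \emph{word} is a finite sequence of letters which does not begin with $0$. Its
length is denoted by $|u|$, and the empty word by $\emptyset$. Let $N_k$ be the
$K$-vector space with basis the words of length at most $k$, and let
$n_k=\dim N_k$. There are $mM^{a-1}\ge M^a/2$ words of length $a\ge1$, and
\begin{equation}\label{eq:nk}
M^k\le n_k\le2M^k .
\end{equation}
Define $I_u\in K[[t]]$ by $I_\emptyset=1$ and $I_{ui}=\int_0^tI_u\omega_i$, and
extend linearly in $u$. Then $I_uI_v=I_{u\sha v}$, where $\sha$ is the shuffle
product \cite{Ch}.

\subsection{Finite periods}\label{sec:fp}
Fix a finite set $\Sigma$ of rational primes outside which the following
conditions hold: $K$ is unramified, $\oX$ has a smooth projective model, the
closure of $D\cup\{b\}$ is \'etale, $t$ is a local parameter along the closure of
$b$, and the $\omega_i$ are integral. We enlarge $\Sigma$ when necessary.

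The letter $\fp$ always denotes a prime of $K$ of degree one whose residue
characteristic $p$ is not in $\Sigma$. By induction on $|u|$, the coefficient
$[t^j]I_u$ is $\fp$-integral for $j<p$. For a word $u$ and $1\le i\le m$ we may
therefore put
$$
\xi_\fp(u,i)=[t^{p-1}]\Bigl(I_u\frac{\omega_i}{dt}\Bigr)\bmod\fp\ \in\F_p .
$$

Let $\cP$ be a set of such primes with distinct residue characteristics. We set
$$
\vartheta_\cP(y)=\sum_{\fp\in\cP,\ p\le y}\log p,\qquad
\delta(\cP)=\limsup_{y\to\infty}\frac{\vartheta_\cP(y)}{y}\in[0,1].
$$
Sets with $\delta(\cP)>0$ exist by Chebotarev's theorem. The ring
$\cA_\cP=\prod_{\fp\in\cP}\F_p\big/\bigoplus_{\fp\in\cP}\F_p$ is a $K$-algebra.
We call
$$
\xi(u,i)=(\xi_\fp(u,i))_{\fp\in\cP}\in\cA_\cP
$$
a \emph{finite period} of length $|u|$. We denote by $Z_k(Y,b;\cP)$ the $K$-span
of the finite periods of length at most $k$. When $K=\Q$ and $\cP$ contains almost
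all primes, we write $Z_k(Y,b)\subset\cA$.

\subsection{The case of the projective line}\label{sec:line}
Let $z_1,\ldots,z_m\in K^\times$ be distinct. Take
$Y=\bP^1\setminus\{0,z_1^{-1},\ldots,z_m^{-1},\infty\}$, $b=0$,
$\omega_0=dt/t$ and $\omega_i=z_i\,dt/(1-z_it)$. For
$u=i_10^{k_1-1}\cdots i_r0^{k_r-1}$ with $i_1,\ldots,i_r\ge1$ we have
$$
\xi_\fp(u,i)=\sum_{0<m_1<\cdots<m_r<p}
\frac{z_{i_1}^{m_1}z_{i_2}^{m_2-m_1}\cdots z_{i_r}^{m_r-m_{r-1}}z_i^{p-m_r}}
{m_1^{k_1}\cdots m_r^{k_r}}\bmod\fp .
$$
These are values of finite multiple polylogarithms, and the length is the weight.
For $m=1$ and $z_1=1$ they are the finite multiple zeta values, with $M=2$. For
$(z_1,z_2)=(1,-1)$ they are, up to sign, the alternating ones, with $M=3$.

\section{A key proposition}

\subsection{Notation}
By a \emph{module} we mean a finite-dimensional $K$-vector space $N$ with an
endomorphism $e_i$ for each letter $i$, such that all sufficiently long products
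of the $e_i$ vanish. It defines a connection on $F\otimes N$ by
$$
\nabla(f\otimes\nu)=df\otimes\nu+\sum_if\omega_i\otimes e_i\nu .
$$
The dual $N^*$ is a module under $e_i\mu=-\mu\circ e_i$, and it defines the dual
connection.

We make $N_k$ a module by letting $e_i$ delete the last letter of a word if this
letter is $i$, and send the word to zero otherwise. The $e_i$ are derivations for
$\sha$. Hence $\nabla$ satisfies the Leibniz rule for the product
$(f\otimes u)(h\otimes v)=fh\otimes(u\sha v)$.

Put $H_k=\bigoplus_{i=1}^m\omega_i\otimes N_k$. Since
$\fm\,\omega_i\subset\Omega$ for every letter $i$, the connection maps
$\fm\otimes N_k$ into $\Omega\otimes N_k$. We have
$$
\Omega\otimes N_k=\nabla(\fm\otimes N_k)\oplus H_k ,
$$
as one sees by filtering by length and using
$\Omega=d\fm\oplus\bigoplus_{i=1}^mK\omega_i$. Let
$$
\red:\Omega\otimes N_k\longrightarrow H_k
$$
be the projection given by this decomposition.

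Let $0\le a<k$ and let $\Lambda\subset H_k^*$ be a subspace. We denote by
$\Lambda_0$ the set of $\lambda\in\Lambda$ which vanish on $H_0$. An element
$\gamma\in\cO\otimes\Lambda\otimes N_a$ defines a linear form $\phi_\gamma$ on
$\Omega\otimes N_{k-a}$, by linearity from
$$
\phi_{f\otimes\lambda\otimes v}(V)=\lambda\bigl(\red((f\otimes v)V)\bigr).
$$
We write $\gamma=\sum_v\gamma_v\otimes v$ with $\gamma_v\in\cO\otimes\Lambda$.

\subsection{Proposition}

\begin{prop}\label{prop:key}
Suppose that $n_a\dim\Lambda<n_{k-a-1}$. Then the following holds for all
sufficiently large $n$. If $\gamma\in\cO_n\otimes\Lambda\otimes N_a$ and
$\phi_\gamma$ vanishes on $\Omega_n\otimes N_{k-a}$, then
$$
\gamma_v\in\cO\otimes\Lambda_0\qquad\text{for every word $v$ of length $a$.}
$$
\end{prop}

\begin{rmk}
Nothing is assumed about $\Lambda$ except its dimension. One cannot conclude that
$\gamma=0$: if $\lambda$ vanishes on $H_{k-a}$, then
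$\phi_{1\otimes\lambda\otimes\emptyset}=0$.
\end{rmk}

\section{Preliminaries for a proof of Proposition \ref{prop:key}}

\subsection{Subspaces stable under the connection}

\begin{lem}\label{lem:sub}
Let $N$ be a module. Every $F$-subspace $E\subset F\otimes N$ stable under
$\nabla$ is of the form $F\otimes N'$ for a submodule $N'\subset N$.
\end{lem}

\begin{proof}
Put $N^0=\bigcap_i\ker e_i$, which is non-zero if $N\ne0$. We first show by
induction on $\dim N$ that every horizontal element $s\in F\otimes N$ lies in
$N^0$. Applying the induction hypothesis to $N/N^0$, we write $s=s_0+s_1$ with
$s_0\in N$ and $s_1\in F\otimes N^0$. Then
$ds_1+\sum_i\omega_i\otimes e_is_0=0$. Since the $\omega_i$ are independent
modulo $dF$, we get $e_is_0=0$ and $ds_1=0$. Thus $s\in N^0$.

Now let $E\ne0$. Choose a complete flag of submodules of $N$, and let $N''$ be its
smallest member with $E\cap(F\otimes N'')\ne0$. This intersection maps
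isomorphically to the top graded piece of $F\otimes N''$, which is the trivial
connection. Hence $E$ contains a non-zero horizontal element $s$, and $s\in N^0$.
We conclude by induction, applied to $N/Ks$.
\end{proof}

\subsection{Small submodules of $N_l^*$}

\begin{lem}\label{lem:small}
Let $l\ge1$ and let $L'\subset N_l^*$ be a submodule with $\dim L'<n_{l-1}$. Then
every element of $L'$ vanishes on $N_1$.
\end{lem}

\begin{proof}
Suppose that $\mu\in L'$ does not vanish on $N_1$, and let $u$ be a shortest word
with $\mu(u)\ne0$. For a word $w=w_1\cdots w_j$, the operator
$e_w=e_{w_1}\cdots e_{w_j}$ deletes the suffix $w$. Let $w$ and $w'$ run over the
words of length at most $l-1$. Then $\mu(e_w(uw'))$ equals $\mu(u)$ if $w=w'$,
and is zero if $w\ne w'$ and $|w|\ge|w'|$. So the $n_{l-1}$ elements
$\mu\circ e_w\in L'$ are linearly independent, a contradiction.
\end{proof}

\subsection{Residues}\label{sec:res}
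Let $\hF$ be the product of the completions of $F$ at the points of $D$. Let
$\Res$ be the sum over these points of the traces to $K$ of the residues. By
Serre duality, the pairing $(\rho,\eta)\mapsto\Res(\rho\eta)$ identifies
$\Omega_n^*$ with the quotient of $\hF/\cO$ by the image of the elements of order
at least $n$ along $D$. Passing to the limit, we obtain the following.
\begin{itemize}
\item Every linear form on $\Omega$ is $\eta\mapsto\Res(\rho\eta)$ for some
$\rho\in\hF$, which is unique modulo $\cO$.
\item If the form vanishes on $\Omega_n$, then $\rho$ can be chosen of order at
least $n$ at every point of $D$.
\end{itemize}

\section{A proof of Proposition \ref{prop:key}}

Put $L=N_{k-a}$ and $N=\Lambda\otimes N_a$, where the $e_i$ act on the second
factor.

\subsection{Step 1}
We show that the forms $\phi_\gamma$ satisfy a differential system. Let
$$
\cE=\bigl\{(\gamma,\rho)\in(\cO\otimes N)\oplus(\hF\otimes L^*)\ \big|\
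\phi_\gamma(V)=\Res\langle\rho,V\rangle\text{ for all }V\in\Omega\otimes L\bigr\}.
$$
This is an $\cO$-module, because $\phi_{f\gamma}(V)=\phi_\gamma(fV)$. By
\S\ref{sec:res} there is a $K$-linear map $\sigma:N\to\hF\otimes L^*$ with
$(\nu,\sigma\nu)\in\cE$ for all $\nu\in N$. We extend it $F$-linearly. Then
\begin{equation}\label{eq:E}
\cE=\{(\gamma,\sigma\gamma+\beta)\mid
\gamma\in\cO\otimes N,\ \beta\in\cO\otimes L^*\}.
\end{equation}

Let $\partial$ be a regular vector field on $X$ which vanishes at $b$. We claim
that $\cE$ is stable under $\nabla_\partial$, acting on both components. First,
$\nabla_\partial$ preserves $\cO\otimes N$. Next let $V\in\Omega\otimes L$, and
let $U\in\fm\otimes L$ be its contraction with $\partial$. For
$G\in\cO\otimes N_a$ we have
$$
\nabla(GU)=(\nabla_\partial G)V+G\,\nabla U ,
$$
and $\red$ kills the left hand side. Hence
$\phi_{\nabla_\partial\gamma}(V)=-\phi_\gamma(\nabla U)$. On the other hand
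$\Res d\langle\rho,U\rangle=0$ gives
$\Res\langle\nabla_\partial\rho,V\rangle=-\Res\langle\rho,\nabla U\rangle$.
The claim follows.

\subsection{Step 2}
Let $\gamma\ne0$ be as in the proposition. By \S\ref{sec:res} we can choose
$(\gamma,\rho)\in\cE$ with $\rho$ of order at least $n$ along $D$. Fix
$\partial\ne0$ as in Step 1, independently of $n$ and $\gamma$, and put
$$
(\gamma^{(j)},\rho^{(j)})=\nabla_\partial^j(\gamma,\rho),\qquad
\rho^{(j)}=\sigma\gamma^{(j)}+\beta^{(j)} .
$$
By \eqref{eq:E}, we have $\beta^{(j)}\in\cO\otimes L^*$. Let $E$ be the $F$-span
of these pairs, and let $R=\dim_FE\le\dim N+\dim L$. Then $E$ is stable under
$\nabla$, and the pairs with $0\le j<R$ form a basis. By Lemma \ref{lem:sub},
projection to the first component gives an exact sequence
\begin{equation}\label{eq:exact}
0\to F\otimes L'\to E\to F\otimes N'\to0
\end{equation}
for some submodules $L'\subset L^*$ and $N'\subset N$.

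Choose a $K$-linear projection $\pi:L^*\to L'$ and bases of $N'$ and $L'$.
Consider the $R\times R$ determinant
$$
W=\det\begin{pmatrix}\gamma^{(j)}\\ \pi\beta^{(j)}\end{pmatrix}_{0\le j<R}
=\det\begin{pmatrix}\gamma^{(j)}\\ \pi\rho^{(j)}\end{pmatrix}_{0\le j<R}.
$$
The two matrices differ by row operations over $\hF$, given by $\pi\sigma$. The
first expression shows that $W\in\cO$. It also shows that $W\ne0$, since
$(\gamma',\sigma\gamma'+\beta')\mapsto(\gamma',\pi\beta')$ is injective on $E$ by
\eqref{eq:exact}.

The operator $\nabla_\partial$ lowers orders along $D$ by at most a constant.
Hence the second expression shows that $W$ has order at least
$$
(\dim L'-\dim N')\,n-C_0
$$
at each point of $D$, with $C_0$ independent of $n$ and $\gamma$. A non-zero
element of $\cO$ cannot vanish at all the points of $D$. So for $n>C_0$ we get
$$
\dim L'\le\dim N'\le n_a\dim\Lambda<n_{k-a-1}.
$$
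By Lemma \ref{lem:small}, the elements of $L'$ vanish on $N_1$.

\subsection{Step 3}
Let $\nu=\sum_v\nu_v\otimes v\in N'$, let $v$ be a word of length $a$, and put
$\lambda=\nu_v$. Since $\gamma\in F\otimes N'$, it suffices to prove that
$\lambda\in\Lambda_0$.

We have $\lambda\otimes\emptyset=e_v\nu\in N'$, and this element is horizontal.
Lift it to $(\lambda\otimes\emptyset,\rho')\in E$. Then
$\nabla_\partial\rho'\in F\otimes L'$ by \eqref{eq:exact}. Let
$\tau\in\hF\otimes N_1^*$ be the restriction of $\rho'$ to $N_1$. By Step 2 we
have $\nabla\tau=0$.

Write $\tau=\tau_0+f$, where $\tau_0$ is the restriction of
$\sigma(\lambda\otimes\emptyset)$ and $f\in F\otimes N_1^*$. Let $\partial'$ be
any regular vector field on $X$ vanishing at $b$. Step 1 and \eqref{eq:E} give
$$
\nabla_{\partial'}f=-\nabla_{\partial'}\tau_0\in\cO\otimes N_1^* .
$$
As $X$ is affine, it follows that $\nabla f$ has at most a simple pole at $b$ and
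no other pole on $X$. No word of length one ends with $0$, so the connection
defined by $N_1^*$ has no pole on $X$. A pole of $f$ on $X$ would therefore give
a pole of $\nabla f$ of order at least two. Thus $f\in\cO\otimes N_1^*$.

Consequently $\tau$, like $\tau_0$, represents $\phi_{\lambda\otimes\emptyset}$ on
$\Omega\otimes N_1$. For $1\le i\le m$ we have
$\omega_i\otimes\emptyset=\nabla(1\otimes i)$, and so
$$
\lambda(\omega_i\otimes\emptyset)
=\Res\langle\tau,\nabla(1\otimes i)\rangle
=\Res d\langle\tau,1\otimes i\rangle=0 .
$$
This proves Proposition \ref{prop:key}. \qed

\section{The main result}

\begin{thm}\label{thm:main}
There is a constant $c>0$, depending only on $K$, $Y$, $b$, $t$ and the forms
$\omega_i$, such that for every $k\ge1$ and every set $\cP$ as in \S\ref{sec:fp},
$$
\dim_KZ_k(Y,b;\cP)\ \ge\ c\,\Bigl(\frac{\delta(\cP)}{k}\Bigr)^{2/3}M^{k/3}.
$$
\end{thm}

\begin{rmk}
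By \eqref{eq:upper}, no bound of this shape can hold for all curves with an
exponent larger than $\log\psi/\log2=0.405\ldots$ in place of $1/3$.
\end{rmk}

\subsection{Some consequences of Theorem \ref{thm:main}}
We first draw three consequences, assuming the theorem.

\begin{cor}
We have $\dim_\Q\sum_{j\le k}Z_{\cA,j}\gg k^{-2/3}2^{k/3}$. In particular this
dimension exceeds $d_k^{\,0.82}$ for large $k$, and the graded algebra
$\bigoplus_kZ_{\cA,k}$ is not finitely generated.
\end{cor}

\begin{proof}
Use \S\ref{sec:line} and $2^{1/3}>\psi^{0.82}$. A finitely generated commutative
graded algebra has polynomial growth.
\end{proof}

\begin{cor}
Suppose that $K=\Q$ and $M\ge3$, and let $\alpha_1,\ldots,\alpha_s\in\cA$. For
large $k$, the space $Z_k(Y,b)$ is not contained in the span of the products of a
finite multiple zeta value of weight at most $1.3\,k$ with a monomial of degree at
most $k$ in $\alpha_1,\ldots,\alpha_s$.
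\end{cor}

\begin{proof}
By \eqref{eq:upper} that span has dimension $O(k^s\psi^{1.3k})$, and
$\psi^{1.3}<3^{1/3}$.
\end{proof}

This applies, for example, to the alternating finite multiple zeta values with
$\alpha_1$ the Fermat quotient of $2$, to elliptic curves with two punctures, and
to all affine curves of genus at least two with a rational base point.

\begin{cor}
Let elements $r(u,i)\in K$ be given for $|u|\le k$ and $1\le i\le m$. If
$\xi_\fp(u,i)\equiv r(u,i)\pmod\fp$ for all these $(u,i)$ and all $\fp\in\cP$,
then $\delta(\cP)\le c^{-3/2}\,k\,M^{-k/2}$.
\end{cor}

\begin{proof}
In this case $\dim_KZ_k(Y,b;\cP)\le1$.
\end{proof}

\subsection{A dual formulation}\label{sec:dual}
Fix $k\ge1$ and a set $\cP$ with $\delta=\delta(\cP)>0$. Put
$d=\dim_KZ_k(Y,b;\cP)$. Let $\Xi:H_k\to\cA_\cP$ be the $K$-linear map sending
$\omega_i\otimes u$ to $\xi(u,i)$, and let $\Lambda\subset H_k^*$ be the
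annihilator of $\ker\Xi$. Then $\dim\Lambda=d$.

Let $H_\Z\subset H_k$ be the span of the $\omega_i\otimes u$ over the ring of
integers of $K$. Each $\xi_\fp$ defines a homomorphism $H_\Z\to\F_p$. Write
$\Tr$ for the trace from $K$ to $\Q$. The map $\lambda\mapsto\Tr\circ\lambda$
identifies
$$
\Lambda_\Z=\{\lambda\in\Lambda\mid\Tr\lambda(H_\Z)\subset\Z\}
$$
with the $\Z$-dual of the free abelian group $H_\Z/(H_\Z\cap\ker\Xi)$. Its rank
is $q=d\,[K:\Q]$. Choose a basis $\lambda_1,\ldots,\lambda_q$ of $\Lambda_\Z$ such
that $\lambda_{q_0+1},\ldots,\lambda_q$ is a basis of $\Lambda_0\cap\Lambda_\Z$.

The group $H_\Z\cap\ker\Xi$ is finitely generated, so $\xi_\fp$ kills it for all
but finitely many $\fp\in\cP$. For these $\fp$ there are
$\theta_{\fp,h}\in\F_p$ with
\begin{equation}\label{eq:theta}
\xi_\fp=\sum_{h=1}^q\theta_{\fp,h}\Tr\lambda_h\qquad\text{on }H_\Z .
\end{equation}
We shall use \eqref{eq:theta} to prove the following statement.

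\begin{prop}\label{prop:det}
We have $d\ge1$. Moreover there is a constant $C_1$, independent of $k$ and $\cP$,
such that
$$
1\le a<k\ \text{ and }\ d\,n_a<n_{k-a-1}
\quad\Longrightarrow\quad\delta M^a\le C_1dk .
$$
\end{prop}

Theorem \ref{thm:main} follows from it. Indeed, if $2d\ge M^{k-3}$ there is
nothing to prove. Otherwise let $a\ge1$ be the largest integer with
$2dM^{2a}<M^{k-1}$. By \eqref{eq:nk} the proposition applies, and the maximality of
$a$ gives
$$
M^{k-3}\le2dM^{2a}\le2d\,(C_1dk/\delta)^2 .
$$

\subsection{Preliminaries for the proof of Proposition \ref{prop:det}}
Fix an integer $J\ge2g+1$ such that all the $\omega_i$ have poles of order at most
$J$ along $D$.

\begin{lem}\label{lem:nonzero}
For all but finitely many $\fp$, there is an $i$ with
$\xi_\fp(\emptyset,i)\ne0$.
\end{lem}

\begin{proof}
The equality $\Omega_J=d\cO_{J-1}+\sum_{i=1}^mK\omega_i$ persists on the fibre at
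$\fp$ for almost all $\fp$. We work on such a fibre, with $p>J$. A form in
$\Omega_j$ with $J<j\le p$ can be moved into $\Omega_{j-1}$ by subtracting an exact
form, by Riemann--Roch and because $j-1\not\equiv0\pmod p$. Hence
$\Omega_p\subset d\cO+\sum_i\F_p\omega_i$.

Suppose that $\xi_\fp(\emptyset,i)=0$ for all $i$. Exact forms have no term
$t^{p-1}dt$, so the residue of $t^{-p}\eta$ at $b$ vanishes for every
$\eta\in\Omega_p$. By Serre duality there is a rational function $f$ which has
polar part $t^{-p}$ at $b$, has no other pole, and vanishes to order at least $p$
along $D$. The form $df$ is everywhere regular and vanishes to order at least
$p-1>2g-2$ along $D$. So $df=0$, and $f$ is the $p$-th power of a function which
has a single simple pole and vanishes on $D$. This forces $g=0$ and $\deg D=1$,
that is, $m=0$. But $m\ge M-1\ge1$.
\end{proof}

Choose $x\in\cO$ with polar divisor $eD$ for some $e\ge1$, and a basis $\cB$ of
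$\Omega_{e+1}$ over $\Q$. We enlarge $\Sigma$ so that $x$ and the elements of
$\cB$ are integral outside $\Sigma$. For $l\ge e+1$, multiplication by $x$ maps
$\Omega_l/\Omega_{l-e}$ injectively to $\Omega_{l+e}/\Omega_l$, and both spaces
have dimension $e\deg D$. Therefore
\begin{equation}\label{eq:span}
\Omega_{en}\subset\sum_{0\le j<n}\ \sum_{\eta\in\cB}\Q\,x^j\eta\qquad(n\ge1).
\end{equation}

\begin{lem}\label{lem:height}
There is a constant $C$ such that, for all $n\ge k\ge1$, there is a positive
integer $\Delta$ with the following properties. Let $0\le j\le2n$, $\eta\in\cB$
and $|u|\le k$, and put $y=\red(x^j\eta\otimes u)$.
\begin{enumerate}
\item We have $\Delta y\in H_\Z$, and all conjugates of the coordinates of
$\Delta y$ have absolute value at most $\exp(Ckn)$.
\item If $p>Cn$, then
$\xi_\fp(\Delta y)\equiv\Delta\,[t^{p-1}]\bigl(x^jI_u\,\eta/dt\bigr)\pmod\fp$.
\end{enumerate}
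\end{lem}

\begin{proof}
Any $\eta\in\Omega$ can be written uniquely as
$\eta=df+\sum_{h=1}^mc_h(\eta)\omega_h$ with $f\in\fm$. Put
$T_i\eta=f\omega_i\in\Omega$. For a word $u=u'i$ we have
\begin{equation}\label{eq:rec}
\eta\otimes u=\nabla(f\otimes u)+\sum_{h=1}^mc_h(\eta)\,\omega_h\otimes u
-T_i\eta\otimes u' ,
\end{equation}
and the same formula holds for $u=\emptyset$ without the last term. Thus each
non-zero coordinate of $\red(\eta\otimes u)$ is obtained, up to sign, by applying
to $\eta$ at most $k$ operators $T_i$ and then one $c_h$. We estimate these
operators.

Let $K'$ be a finite extension of $K$ over which the points $P$ of $D$ are
rational, and choose rational local parameters $t_P$. Write
$\eta=\sum_s\eta_{P,s}t_P^s\,dt_P$ and $f=\sum_sf_{P,s}t_P^s$. For a place $w$ of
$K'$ put
$$
|\eta|_w=\max_{P\in D,\ s<J}|\eta_{P,s}|_w .
$$
Below, $(R_w)_w$ denotes a family of real numbers $\ge1$, almost all equal to $1$.
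It depends only on the fixed data and may be enlarged from line to line. By
Eisenstein's theorem, the $s$-th Laurent coefficient of a fixed rational function
or form is bounded at $w$ by $R_w^{|s|+1}$. Put
$$
\kappa_w(l)=R_w^{\,l}\max_{1\le s\le l}|s|_w^{-1}.
$$

Let $\eta\in\Omega_l$ with $l\ge J$. Then $f\in\cO_l$ and
$T_i\eta\in\Omega_{l+J}$. We claim that
\begin{equation}\label{eq:step}
|c_h(\eta)|_w,\quad|f_{P,s}|_w\ \ (s\le2J),\quad|T_i\eta|_w
\quad\le\quad\kappa_w(l)\,|\eta|_w .
\end{equation}
For $s\le-J$ we have $f_{P,s}=\eta_{P,s-1}/s$, and the bound is clear. Regard the
$c_h$ and the $f_{P,s}$ with $-J<s\le2J$ as unknowns. They satisfy the following
linear equations:
\begin{itemize}
\item the equality of the coefficients of $t_P^s\,dt_P$ in $df+\sum c_h\omega_h$
and in $\eta$, for $-J\le s<J$;
\item $\Res(f\alpha)=0$ for $\alpha$ in a basis of
$H^0(\oX,\Omega^1((2J+1)D+b))$.
\end{itemize}
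The second equations hold because $f(b)=0$, and they involve only the $f_{P,s}$
with $s\le2J$. The matrix of this system does not depend on $\eta$ or $l$, and its
right hand sides are bounded by $\kappa_w(l)|\eta|_w$.

The matrix is injective. Indeed, by Serre duality a solution of the homogeneous
system comes from a function $f\in\fm\otimes K'$. Then $df+\sum c_h\omega_h$ is
regular on $X$ and vanishes to order at least $J>2g-2$ along $D$. So it is zero,
and hence $c_h=0$ and $f=0$. Applying a fixed left inverse, we obtain the first two
bounds in \eqref{eq:step}. The third follows, since the coefficients of
$f\omega_i$ of order less than $J$ involve only the $f_{P,s}$ with $-l\le s<2J$.

Now start from $x^j\eta$ as in the statement, and put $l=(3e+1+J)n$. All the forms
which arise from \eqref{eq:rec} lie in $\Omega_l$. Multiplying the Laurent series
of $x$ and $\eta$ gives $|x^j\eta|_w\le R_w^{\,l}$. So the coordinates of $y$ are
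bounded at $w$ by $\kappa_w(l)^{k+2}$. Choose a positive integer $r$ with
$R_w\le|r|_w^{-1}$ at the finite places and $R_w\le r$ at the infinite places. Then
$$
\Delta=\bigl(r^l\operatorname{lcm}(1,\ldots,l)\bigr)^{k+2}
$$
satisfies (1), since $\log\operatorname{lcm}(1,\ldots,l)=O(l)$.

For (2), take $C$ so large that $p>Cn$ implies $p>\max(l,r)$ and that the $t_P$
are local parameters along the closure of $D$ above $p$. By \eqref{eq:step}, in
each use of \eqref{eq:rec} the $c_h$ and the polar parts of $f$ are $\fp$-integral.
Then $f$ is integral on the model of $X$. Otherwise, multiplying $f$ by a positive
power of $p$ and reducing, we would get a non-zero function on the fibre of $\oX$
which has no pole and vanishes at $b$.

As $f(b)=0$, the coefficient $[t^p](fI_u)$ involves only the coefficients of $I_u$
of degree less than $p$. So it is $\fp$-integral, and
$$
[t^{p-1}]\frac{d(fI_u)}{dt}=p\,[t^p](fI_u)\equiv0\pmod\fp .
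$$
Now (2) follows from \eqref{eq:rec} by induction on $|u|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:det}}

By Lemma \ref{lem:nonzero} and \eqref{eq:theta}, for all but finitely many
$\fp\in\cP$ we have
\begin{equation}\label{eq:nonzero}
(\theta_{\fp,1},\ldots,\theta_{\fp,q_0})\ne0 .
\end{equation}
In particular $d\ge1$. Let $a$ be as in the statement. We keep $k$, $a$ and $\cP$
fixed and let $n$ tend to infinity.

Let $Q=nmM^{a-1}$ be the number of pairs $(j,v)$ with $0\le j<n$ and $|v|=a$. We
form a matrix whose rows $\mathbf r(h,j,v)$ are indexed by these pairs and by
$1\le h\le q$. Its columns are indexed by the triples $(j',\eta,u)$ with
$0\le j'<n$, $\eta\in\cB$ and $|u|\le k-a$. Its entries are
$$
\Tr\lambda_h\bigl(\Delta\red(x^{j+j'}\eta\otimes(v\sha u))\bigr).
$$
By Lemma \ref{lem:height} (1), they are integers of size $O(\exp(Ckn))$.

Let $\Gamma$ be the group generated by the rows, and let $\iota$ be its index in
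the group of integer points of $\Q\Gamma$. Then $\iota$ divides every minor whose
size is the rank of the matrix. This rank is at most $qQ$, so
\begin{equation}\label{eq:iota}
\log\iota\le qQ\,(Ckn+o(n)).
\end{equation}

Suppose that $\sum c_{h,j,v}\,\mathbf r(h,j,v)=0$ with rational coefficients, and
put
$$
\gamma=\sum c_{h,j,v}\,x^j\otimes\lambda_h\otimes v
\ \in\ \cO_{en}\otimes\Lambda\otimes N_a .
$$
By \eqref{eq:span}, the form $\Tr\circ\,\phi_\gamma$ vanishes on the $K$-vector
space $\Omega_{en}\otimes N_{k-a}$. Hence so does $\phi_\gamma$. For large $n$,
Proposition \ref{prop:key} gives $c_{h,j,v}=0$ for all $h\le q_0$. There is
therefore a homomorphism $\Gamma\to\Z^{q_0Q}$ which sends the rows with $h\le q_0$
to the standard basis and the other rows to zero.

Let $\fp\in\cP$ with $Cn<p\le Q$. For large $n$, both \eqref{eq:theta} and
\eqref{eq:nonzero} hold for $\fp$. The homomorphism just constructed shows that
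the $Q$ elements
$$
\sum_{h=1}^q\theta_{\fp,h}\,\mathbf r(h,j,v)\ \in\ \Gamma/p\Gamma
$$
are linearly independent. On the other hand, reduce their entries modulo $p$. By
\eqref{eq:theta} and Lemma \ref{lem:height} (2), the entry in the column
$(j',\eta,u)$ becomes
$$
\Delta\,[t^{p-1}]\Bigl(x^jI_v\cdot x^{j'}I_u\frac{\eta}{dt}\Bigr)\bmod\fp .
$$
This depends linearly on the image of $x^jI_v$ in $\F_p[t]/(t^p)$. So the reduced
rows span a space of dimension at most $p$. Reduction of entries thus has a kernel
of dimension at least $Q-p$ on $\Gamma/p\Gamma$. By the theory of elementary
divisors, $p^{Q-p}$ divides $\iota$.

Using the primes with $Cn<p\le Q/2$ and comparing with \eqref{eq:iota}, we obtain
$$
\frac Q2\bigl(\vartheta_\cP(Q/2)-\vartheta_\cP(Cn)\bigr)\le qQ\,(Ckn+o(n)).
$$
By the prime number theorem, $\vartheta_\cP(Cn)\le Cn+o(n)$. Since $Q/2$ runs
through an arithmetic progression, the upper limit of $\vartheta_\cP(Q/2)/n$ is
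$\delta mM^{a-1}/2\ge\delta M^a/4$. Hence
$$
\delta M^a\le4(C+2Cqk)\le12\,C\,[K:\Q]\,dk .
$$
This proves Proposition \ref{prop:det}, and with it Theorem \ref{thm:main}. \qed

\end{document}
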